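\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
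\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title[Serre weights over highly ramified fields]{Crystalline Serre weights of wildly ramified representations over highly ramified fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/\Q_p$ have ramification index $e\ge 25p^2$. We prove that a mod $p$ representation of $G_K$ of any dimension has crystalline lifts of all regular Hodge types allowed by its determinant, provided that the extensions between consecutive Jordan--H\"older factors have depth less than $pe/(p-1)-7p^2$. This bound is sharp up to the additive constant, and $p=2$ is allowed.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$ with ramification index $e$, and let $\rb:G_K\to\GL_n(\Fb)$ be continuous. The local problem behind the weight part of Serre's conjecture is to find the Hodge--Tate weights of the crystalline lifts of $\rb$. In particular, one wants to compute the set $W^{\mathrm{cris}}(\rb)$ of Serre weights in which $\rb$ has such a lift (see \cite{GHS18}, \cite{BGK26}). For $n=2$ this set was determined in \cite{GLS14,GLS15} when $p>2$, and by Wang \cite{Wan17} when $p=2$. It can be expressed through the ramification filtration \cite{DDR16,CEGM17}. If $e$ is large, the less ramified extensions, and in particular the split ones \cite{GS11}, have every weight permitted by their determinant.

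Much less is known when $n>2$, especially for wildly ramified $\rb$. The explicit conjectures of \cite{GHS18,BGK26} concern semisimple representations. The papers \cite{LLHLM22a,LLHLM22b} allow wild ramification under genericity hypotheses, which force $p$ to be large compared with $n$ and $e$. Without such hypotheses, Emerton and Gee \cite{EG23} proved that $W^{\mathrm{cris}}(\rb)$ is not empty; the peu ramifi\'ee case is in \cite{GHLS17}. In this paper we determine all the regular Hodge types of crystalline lifts for a large class of wildly ramified representations, of any dimension and with any semisimplification.

Set $e^*=pe/(p-1)$. The depth of a representation is its largest upper ramification break. Fix a Jordan--H\"older filtration $0=\rb_0\subset\dots\subset\rb_\ell=\rb$, and put $\tau_i=\rb_i/\rb_{i-1}$ and $n_i=\dim\rb_i$. The subquotients $\rb_{i+1}/\rb_{i-1}$ have depth at most $e^*$. We call $i\in\{1,\dots,\ell-1\}$ \emph{deep} if $\rb_{i+1}/\rb_{i-1}$ has depth at least $e^*-7p^2$. A regular Hodge type $\mu$ determines characters $\theta_1(\mu),\dots,\theta_n(\mu)$ of the inertia group $I_K$ (see \S1.1). We prove the following.

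\begin{thm}[Theorem \ref{main}]\label{intro}
Suppose that $e\ge 25p^2$ and that $\tau_i\not\cong\tau_{i+1}(1)$ for every deep $i$. Let $\mu$ be a regular Hodge type such that
\[
\det\rb_i|_{I_K}=\theta_1(\mu)\cdots\theta_{n_i}(\mu)
\]
for $i=\ell$ and for every deep $i$. Then $\rb$ has a crystalline lift of Hodge type $\mu$.

In particular, if no index is deep, then $\rb$ has a crystalline lift of regular Hodge type $\mu$ if and only if $\det\rb|_{I_K}=\theta_1(\mu)\cdots\theta_n(\mu)$.
\end{thm}

The constants do not depend on $n$, on $\mu$ or on the residue field. No condition is placed on the extensions between non-consecutive factors. The classes that make $i$ not deep form a subspace of $\mathrm{Ext}^1(\tau_{i+1},\tau_i)$ whose codimension is at most a fraction $(7p^2+1)/e$ of the dimension. Some condition on the depth is needed: a tr\`es ramifi\'ee extension has depth $e^*$, and by \cite{Fon85} it has no crystalline lift with Hodge--Tate weights $\{0,1\}$.

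It follows that a representation whose consecutive extensions are peu ramifi\'ees acquires all weights over every sufficiently ramified extension of $K$, even a tame one. Moreover, one extension of degree $25p^2$ does this for all representations of all dimensions at once (Corollary \ref{basechange}).

The lifts in Theorem \ref{intro} usually cannot be ordinary. We use the theorem of Emerton and Gee that having a crystalline lift of type $\mu$ is a closed condition in families of $(\varphi,\Gamma)$-modules, and we exhibit $\rb$ as a limit of representations with ordinary lifts. In other words, we show that $\rb$ lies on many components of their stack; for $n=2$, intersections of components are studied in \cite{Kan22}. The diagonal characters are altered two at a time, by a family in which the flag does not extend to the special fibre. The main difficulty is to stop the neighbouring extension class from becoming deep during this step. We do so by Tate duality, which turns it into a question about classes of very small depth.

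Sections 2 and 3 collect what we need about depth and about families. Section 4 contains the main lemma, which is the step just described. In Section 5 we deform $\rb$ to a representation to which that lemma applies, and in Section 6 we deduce the theorems. Our results are local. We do not prove that the weights found here are modular (see Remark \ref{last}).

\subsection{Notations}
Let $k$ be the residue field of $K$, let $f=[k:\F_p]$, and let $\pi$ be a uniformizer. Put $K_\infty=\bigcup_m K(\pi^{1/p^m})$ for a compatible choice of roots. The field of norms identifies $G_\infty=G_{K_\infty}$ with the absolute Galois group of $k((u))$. We write $G_K^r$ and $G_\infty^r$ for the upper ramification groups of $K$ and $k((u))$, and $v$ for the $u$-adic valuation. The valuation of a matrix is the least valuation of its entries.

Representations are defined over a finite field $\F\supset k$, which we enlarge freely, and points of $\F$-schemes are $\Fb$-points. We write $\omega$ for the mod $p$ cyclotomic character, $V(1)=V\otimes\omega$, and $H^i(V)=H^i(G_K,V)$.

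The cyclotomic character has Hodge--Tate weight $1$. A \emph{regular Hodge type} is a collection $\mu$ of integers $\mu_{\kappa,1}>\dots>\mu_{\kappa,n}$, indexed by the embeddings $\kappa:K\hookrightarrow\overline{\Q}_p$. A crystalline representation has type $\mu$ if these are its $\kappa$-labeled Hodge--Tate weights. Let $\theta_i(\mu)$ be the restriction to $I_K$ of the reduction of a crystalline character with weights $(\mu_{\kappa,i})_\kappa$. Such a character is unique up to unramified twist.

\section{Depth of extension classes}
The depth $d(V)$ of a representation of $G_K$ is the infimum of the $r>0$ for which $G_K^r$ acts trivially. If $V$ is tame and $c\in H^1(V)$, then $d(c)$ is the depth of the corresponding extension. We make the same definitions for $G_\infty$.

\begin{lemma}\label{norms}
Restriction to $G_\infty$ is a depth preserving equivalence between representations of $G_K$ and of $G_\infty$ of depth less than $e^*$.
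\end{lemma}
\begin{proof}
For a $p^m$th root of unity $\zeta$, the valuation of $\zeta-1$, normalized for $K(\pi^{1/p^m})$, is at least $e^*$. So the Herbrand function of $K_\infty/K$ is the identity on $[0,e^*]$. Hence $G_\infty G_K^{e^*}=G_K$, and $G_\infty\cap G_K^r=G_\infty^r$ for $r\le e^*$ by \cite[\S3.3]{Win83}.
\end{proof}

We call $V$ \emph{monomial} if it is a direct sum of representations induced from characters of unramified extensions of $K$. Absolutely irreducible representations are monomial, and so are duals and tensor products of monomial representations.

\begin{lemma}\label{orth}
Let $V$ be monomial and let $c\in H^1(V)$.
\begin{enumerate}
\item We have $d(c)\le e^*$.
\item Let $0\le s<e^*$. Then $d(c)<e^*-s$ if and only if $c$ is orthogonal, under Tate duality, to all classes of depth at most $s$ in $H^1(V^\vee(1))$.
\item If $H^2(V)=0$, then $d(c)<e^*$, and $H^1(V)\to H^1(G_\infty,V)$ is injective.
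\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), Shapiro's lemma reduces us to a character $V$. The extension $L/K$ cut out by $V$ and $\omega$ has degree prime to $p$, and passing to $L$ multiplies both $e^*$ and all depths by $e(L/K)$. Taking isotypic parts, we may thus assume that $V$ and $\omega$ are trivial. The statements are then the classical description of the ramification of Kummer extensions, and the orthogonality of the unit filtration under the Hilbert symbol; see \cite{Dal16}.

The classes of depth $0$ in $H^1(V^\vee(1))$ are the unramified ones. They form a space of dimension $\dim H^0(V^\vee(1))=\dim H^2(V)$. So (3) follows from (2) and Lemma \ref{norms}.
\end{proof}

Let $D(V)=(V\otimes_{\F_p}k((u))^{\mathrm{sep}})^{G_\infty}$ be the \'etale $\varphi$-module of $V$. It is a direct sum of $\F((u))$-spaces $D_j$, for $j\in\mathbb{Z}/f$, with maps $\varphi:D_{j-1}\to D_j$ which are $\F$-linear and semilinear for $u\mapsto u^p$. We have $H^1(G_\infty,V)=D(V)/(\varphi-1)D(V)$.

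If $V$ is monomial, the $D_j$ have bases which together fall into cycles $(\fe_l)$ with $\varphi(\fe_{l-1})=\lambda_lu^{a_l}\fe_l$ and $\lambda_l\in\F[[u]]^\times$. One can choose the $\lambda_l$ constant and each $a_l$ in any prescribed interval of $p$ consecutive integers. For any such basis we set
\[
v\Big(\sum_l\gamma_l\fe_l\Big)=\min_l\big(v(\gamma_l)+v(\fe_l)\big),\qquad v(\fe_l)=\sum_{i\ge1}a_{l+i}p^{-i}.
\]
This is the valuation induced by that of the maximal tame extension of $k((u))$. If $V$ is a character, then $V|_{I_K}$ corresponds bijectively to $\sum_jp^{-j}a_j$ modulo $p^f-1$, and the unramified twist is recorded by $\prod_j\lambda_j(0)$.

\begin{lemma}\label{AS}
Let $V$ be monomial and $s\ge0$. A class in $H^1(G_\infty,V)$ has depth at most $s$ if and only if it is represented by some $x\in D(V)$ with $v(x)\ge-s$. These classes form a space of dimension at most $(s+1)f\dim V$.
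\end{lemma}
\begin{proof}
As above, the first statement reduces to the trivial character, where it is Artin--Schreier theory. The second follows because $\varphi-1$ is bijective on the elements of positive valuation.
\end{proof}

\section{Families of Galois representations}
Let $A$ be an $\F$-algebra of finite type. A \emph{family} over $A$ is a projective \'etale $(\varphi,\Gamma)$-module with $A$-coefficients. We use the following results of \cite{EG23}, which hold for all $p$. Here $\mathbb{C}^\flat$ is the tilt of the completed algebraic closure of $K$.

\begin{enumerate}
\item[(F1)] (\S2.7, \S3.6.) Families are equivalent to projective \'etale $(\varphi,G_K)$-modules over $\mathbb{C}^\flat\widehat\otimes A$, and to Galois representations when $A$ is finite. Restriction to $G_\infty$ gives an \'etale $\varphi$-module $D$ over $(k\otimes A)((u))$. These constructions are exact and commute with base change.
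\item[(F2)] (\S5.1, \S5.2.) The Herr complex of a family is a perfect complex of $A$-modules in degrees $[0,2]$. It commutes with base change, its terms are exact functors of the family, its $H^1$ classifies extensions, and it computes Galois cohomology when $A$ is finite. Cup products into $H^2(A(1))=A$ specialize to the Tate pairing.
\item[(F3)] (Theorem 4.8.12.) The points of $\Spec A$ at which a family has a crystalline lift of type $\mu$ form a Zariski closed set.
\end{enumerate}

By (F2), near a point where $H^2$ of the fibre vanishes, $H^1$ commutes with base change. It is free there if $H^0$ of the fibre also vanishes. This gives the next lemma.

\begin{lemma}\label{extend}
Let $\rb'\subset\rb$ satisfy $H^2(\Hom(\rb/\rb',\rb'))=0$. Given a family with fibre $\rb'$ at some point, there is near that point an extension of the constant family $\rb/\rb'$ by it, with fibre $\rb$. \qed
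\end{lemma}

\begin{defn}
A set of isomorphism classes of representations is closed if, in every family, the points whose fibre belongs to it form a Zariski closed set. We say that $\rb$ is a limit of representations with a given property if it lies in every closed set that contains all such representations.
\end{defn}

Thus a limit of limits is a limit, and by (F3) the existence of a crystalline lift of type $\mu$ passes to limits.

\begin{defn}
A generic flagged representation is a representation $\rb$ with a stable full flag $(\rb_i)$ whose characters $\chi_i=\rb_i/\rb_{i-1}$ satisfy $\chi_i\chi_j^{-1}\notin\{1,\omega\}$ for all $i\ne j$. We write $c_i\in H^1(\chi_i\chi_{i+1}^{-1})$ for the class of $\rb_{i+1}/\rb_{i-1}$.
\end{defn}

This condition places no restriction on the characters $\chi_i|_{I_K}$. The next lemma is standard.

\begin{lemma}\label{ordinary}
A generic flagged representation with $\chi_i|_{I_K}=\theta_i(\mu)$ for all $i$ has a crystalline lift of type $\mu$.
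\end{lemma}
\begin{proof}
Lift $\chi_i$ to a crystalline character $\widetilde\chi_i$ with weights $(\mu_{\kappa,i})_\kappa$. Suppose that $\rb_i$ has been lifted to a crystalline successive extension $\rho_i$ of these characters, and put $T=\Hom(\widetilde\chi_{i+1},\rho_i)$. Genericity gives $H^0(T)=H^2(T)=0$, so the class of $\rb_{i+1}$ lifts to $H^1(T)$. The Hodge--Tate weights of $T[1/p]$ are positive. Hence $H^1_f(T[1/p])$ and $H^1(T[1/p])$ both have dimension $i[K:\Q_p]$, and the lifted extension is crystalline.
\end{proof}

We construct families by a contraction argument of a familiar kind (compare \cite{CL11} and \cite[\S4.5]{EG23}).

\begin{lemma}\label{height}
Let $\Phi_j\in\GL_n(A((u)))$, for $j\in\mathbb{Z}/f$, satisfy $v(\Phi_j)+v(\Phi_j^{-1})\ge-e$. There is a family over $A$ for which $\varphi:D_{j-1}\to D_j$ has matrix $\Phi_j$. Its formation commutes with base change, and is not affected by changing bases by elements of $\GL_n(A[[u]])$ or by scalar powers of $u$. Block upper triangular matrices give an extension of the families attached to the diagonal blocks, and its class is linear in the off-diagonal block.
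\end{lemma}
\begin{proof}
By (F1) we need matrices $C_g=(C_{g,j})_j$, for $g\in G_K$, giving a semilinear action that commutes with $\varphi$. Commuting with $\varphi$ means that $C_g$ is fixed by
\[
T_g(C)_j=\Phi_j\,\varphi(C_{j-1})\,g(\Phi_j)^{-1}.
\]
We have $g(u)=\epsilon u$ with $v(\epsilon-1)\ge e^*$. Write $\Phi_j=u^a\Phi'$ with $v(\Phi')=0$. Then $v(g(\Phi')-\Phi')\ge e^*+1$ and $v(\Phi'^{-1})\ge-e$. Therefore
\[
v(T_g(1)-1)\ge 1+\frac{e}{p-1},\qquad v(T_g(C)-T_g(C'))\ge p\,v(C-C')-e.
\]
So $T_g$ has a unique fixed point with $v(C_g-1)>e/(p-1)$, namely $\lim_mT_g^m(1)$. It is continuous in $g$. Uniqueness gives the cocycle relation, the equality $C_g=1$ for $g\in G_\infty$, and the statements on changes of basis. The other statements are read off from the iteration.
\end{proof}

\section{The main lemma}
In this section we assume $e\ge25p^2$.

\begin{lemma}\label{move}
Let $\rb$ be a generic flagged representation, and suppose that $d(c_i)<e^*-4p^2$ for some $i$. Let $\theta$ be a character of $I_K$ which extends to $G_K$. Then $\rb$ is a limit of generic flagged representations $\rb'$ such that:
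\begin{enumerate}
\item $\rb'_{i-1}=\rb_{i-1}$ and $\rb'/\rb'_{i+1}=\rb/\rb_{i+1}$, compatibly with the flags;
\item $\chi_i'|_{I_K}=\theta$ and $\chi_i'\chi_{i+1}'=\chi_i\chi_{i+1}$;
\item if $i>1$ and $d(c_{i-1})<e^*-5p^2$, then $d(c'_{i-1})<e^*-4p^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\eta=\chi_{i-1}^{-1}\omega$ if $i>1$, and $\eta=1$ if $i=1$. Then $W=(\rb_{i+1}/\rb_{i-1})\otimes\eta$ is an extension of $\chi_{i+1}\eta$ by $\psi=\chi_i\eta$.

\emph{Step 1: a normal form.} Let $R=e-2p^2$. Choose bases $\fe_j,\ff_j$ of $D(W)_j$ with
\[
\varphi(\fe_{j-1})=u^{a_j}\lambda_j\fe_j,\qquad
\varphi(\ff_{j-1})=u^{a_j}(x_j\fe_j+\lambda_j'u^{r_j}\ff_j),
\]
where $\lambda_j,\lambda_j'\in\F^\times$, $0\le a_j\le p-1$ and $R\le r_j\le R+p-1$. The class $c_i$ is represented by the element with components $\lambda_j'^{-1}u^{-r_j}x_j\,\fe_j\otimes\ff_j^\vee$. The $j$th component has valuation at most $v(x_j)-pR/(p-1)$, and $pR/(p-1)\ge e^*-4p^2$. By Lemma \ref{AS} we can therefore take $x_j\in\F[[u]]$.

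By Lemma \ref{height}, the choice $x_j=1+u$ also comes from a class in $H^1(\chi_i\chi_{i+1}^{-1})$. By genericity this class lifts to $H^1(\Hom(\chi_{i+1},\rb_i))$. Add a variable multiple of the lift to the class of $\rb_{i+1}$, and apply Lemma \ref{extend}. This changes neither $\rb_i$ nor $\rb/\rb_{i+1}$. So it suffices to prove the conclusion when
\begin{equation}\label{x01}
x_j=x_{j,0}+x_{j,1}u+\cdots,\qquad x_{j,0}\,x_{j,1}\ne0\quad\text{for all }j.
\end{equation}
The hypothesis on $d(c_i)$ will not be used again.

\emph{Step 2: the family.} Let $0\le\xi_j\le p-1$ be integers, to be chosen below. Over $A=\F[t]$, define a linear automorphism $B_t$ by
\[
B_t(\fe_j)=\fe_j+tu^{-\xi_j}\ff_j,\qquad B_t(\ff_j)=\ff_j,
\]
and put $\varphi_t=\varphi\circ B_t$. The matrices of $\varphi_t$ satisfy $v(\Phi_j)+v(\Phi_j^{-1})\ge-r_j-2p\xi_{j-1}\ge-e$. So they define a family $\cW$ with constant determinant. Its fibre $W_0$ is $W$, by Lemma \ref{orth}(3).

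Let $P(t)$ be the product over $j$ of the factors $tx_{j,0}$ if $\xi_{j-1}>0$, and $\lambda_j+tx_{j,0}$ if $\xi_{j-1}=0$. Fix $t$ with $P(t)\ne0$. The vectors $\fg_j=\fe_j+y_j\ff_j$ span a $\varphi_t$-stable line exactly when
\[
y_j=\frac{\lambda_j'u^{r_j}z_j}{\lambda_j+x_jz_j},\qquad\text{where } z_j=tu^{-p\xi_{j-1}}+\varphi(y_{j-1}).
\]
For $y_{j-1}\in u^R\Fb[[u]]$ the denominator has valuation $-p\xi_{j-1}$. The right hand side is then a contraction of $(u^R\Fb[[u]])^f$, so there is a solution in this set. We have $\varphi_t(\fg_{j-1})=u^{a_j}(\lambda_j+x_jz_j)\fg_j$. By Lemma \ref{height}, $W_t$ contains a character $\psi_t$ with exponents $a_j-p\xi_{j-1}$ and unramified parameter $P(t)$.

The sum $\sum_jp^{-j}\xi_j$ takes every value modulo $p^f-1$, so we can choose the $\xi_j$ with $\psi_t\eta^{-1}|_{I_K}=\theta$. By genericity and (F2), the class of $\rb_{i+1}$ extends near $t=0$ to an element of $H^1(\Hom(\cW\otimes\eta^{-1},\rb_{i-1}))$. For any such element, Lemma \ref{extend} gives a family through $\rb$. Since $P$ is not constant, almost all its fibres are generic, and they satisfy (1) and (2). It remains to choose this element so that (3) holds. From now on $i>1$ and $d(c_{i-1})<e^*-5p^2$.

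\emph{Step 3: duality.} Genericity gives $H^0(W)=H^2(W)=0$. After shrinking $\Spec A$ around $0$, the modules $\cH=H^1(\cW)$ and $\cH'=H^1(\cW^\vee(1))$ are free, dual to each other, and compatible with base change. In Step 4 we construct, after further shrinking, a direct summand $\cS\subset\cH$ with two properties.
\begin{enumerate}
\item[(a)] For almost all $t$, $\cS_t$ contains the image of every class of depth at most $4p^2$ in $H^1(\psi_t)$.
\item[(b)] Every element of $\cS_0$ is the image of a class of depth at most $5p^2$ in $H^1(\psi)$.
\end{enumerate}
Let $c\in\cH_0'=H^1(\Hom(W\otimes\eta^{-1},\chi_{i-1}))$ be the class of $\rb_{i+1}/\rb_{i-2}$. Its image in $H^1(\psi^{-1}\omega)$ is $c_{i-1}$. By (b) and Lemma \ref{orth}(2), $c$ is orthogonal to $\cS_0$. So $c$ extends to a section of $\cS^\perp$. Near $0$, the map $H^1(\Hom(\cW\otimes\eta^{-1},\rb_{i-1}))\to\cH'$ is a surjection of free modules, again by genericity. We can thus choose the element in Step 2 to lift this section. Then (a) and Lemma \ref{orth}(2) give (3).

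\emph{Step 4: construction of $\cS$.} Let $\fN$ be the $A[[u]]$-span of the $\fe_j$ and $\ff_j$, let $m=4p+1$, and put
\[
\Lambda=\bigoplus_j\big(u^{a_j-pm}A[[u]]\fe_j\oplus u^{-5p}A[[u]]\ff_j\big),\qquad
\Lambda'=B_t^{-1}(u^{-m}\fN).
\]
We have $\Lambda'\subset\Lambda$ because $m+\xi_j\le5p$, and $\varphi_t(\Lambda')=\varphi(u^{-m}\fN)\subset\Lambda$ because $R\ge pm$. We claim that, in the fibre at $t=0$,
\begin{equation}\label{inj}
y\in D(W),\quad(\varphi-1)y\in\Lambda_0\quad\Longrightarrow\quad y\in\Lambda_0'.
\end{equation}
Write $y=\sum_j(\gamma_j\fe_j+\gamma_j'\ff_j)$. Suppose that the largest pole order $M$ of the coefficients exceeds $m$, and is attained at the index $j-1$. Let $\alpha,\alpha'$ be the coefficients of $u^{-M}$ in $\gamma_{j-1},\gamma_{j-1}'$. The coefficient of $\fe_j$ in $(\varphi-1)y$ is
\[
u^{a_j-pM}\big((\lambda_j\alpha+x_{j,0}\alpha')+x_{j,1}\alpha'u+O(u^2)\big)-\gamma_j.
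\]
By \eqref{x01}, the first term has valuation at most $a_j-pM+1$. This is less than $-M\le v(\gamma_j)$, and less than $a_j-pm$. So $(\varphi-1)y\notin\Lambda_0$, which proves \eqref{inj}.

Choose an $A$-linear map $w:\cH\to D(\cW)$ representing restriction to $G_\infty$. The map $\varphi_t$ multiplies pole orders by $p$, up to an error bounded independently of $t$. Hence, for large $M$, the lattice $\Lambda''=B_t^{-1}(u^{-M}\fN)$ has the following property: for every $t$, any $y\in D(W_t)$ with $(\varphi_t-1)y\in w(\cH_t)+\Lambda_t$ lies in $\Lambda''_t$. For large $M'$ we get a map of finite free $A$-modules
\[
\beta:\cH\oplus\Lambda''/\Lambda'\longrightarrow u^{-M'}\fN/\Lambda,\qquad(h,y)\longmapsto w(h)-(\varphi_t-1)y.
\]
As $A$ is a principal ideal domain, $\cK=\ker\beta$ is a direct summand. We have $\cK_t\subset\ker\beta_t$ for all $t$, with equality for almost all $t$. By \eqref{inj}, $\cK_0\to\cH_0$ is injective. So near $0$ the image $\cS$ of $\cK$ in $\cH$ is a direct summand. Every class in $\cS_t$ is represented over $G_\infty$ by an element of $\Lambda_t$, and for almost all $t$ every class so represented lies in $\cS_t$.

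We check (a). The exponents of $\psi_t$ are at most $p-1$, so $v(\fg_j)\le1$. By Lemma \ref{AS}, a class of depth at most $4p^2$ is represented by $\sum_j\gamma_j\fg_j$ with $v(\gamma_j)\ge-4p^2-1\ge a_j-pm$. This element lies in $\Lambda_t$, since $v(y_j)\ge R$.

We check (b). Since $R\ge5p^2$, the Frobenius of the quotient $D(W)/D(\psi)$ is topologically nilpotent on $\bigoplus_ju^{-5p}\F[[u]]\ff_j$. So $\varphi-1$ is bijective on this lattice. Consequently every element of $\Lambda_0$ is congruent modulo $(\varphi-1)D(W)$ to an element of $\bigoplus_ju^{-5p^2}\F[[u]]\fe_j$. As $v(\fe_j)\ge0$, the latter represents a class of depth at most $5p^2$ in $H^1(G_\infty,\psi)$. That class extends to $G_K$ with the same depth, by Lemma \ref{norms}. Finally $H^1(W)\to H^1(G_\infty,W)$ is injective by Lemma \ref{orth}(3), and (b) follows.
\end{proof}

\section{Reduction to the generic case}
We return to an arbitrary $\rb$ with Jordan--H\"older factors $\tau_1,\dots,\tau_\ell$. In suitable bases, $D(\tau_i)$ has matrices $g_ju^{\mathbf a_j}$. Here $g_j$ is a constant monomial matrix, and $u^{\mathbf a_j}$ is diagonal with non-decreasing exponents in $[0,p-1]$. We let the $g_j$, for all $i$, vary over
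\[
\cG=\prod_{i=1}^{\ell}(\GL_{\dim\tau_i})^f.
\]
If $e\ge p-1$, Lemma \ref{height} gives families $\cT_i$ over $\cG$. Let $g^0\in\cG$ be the original point. The fibre of $\cT_i$ at $g^0$ is irreducible, hence tame, and so it is $\tau_i$ by Lemma \ref{norms}. The restriction of $\det\cT_i$ to inertia is the same at all points.

\begin{lemma}\label{dissolve}
At the points of a dense open subset $\cG^\circ\subset\cG$, the matrices of each $\cT_i$ become upper triangular after a change of bases over $\Fb[[u]]$. The diagonal entries have valuations in $[0,p-1]$, and the $n$ resulting characters have no ratio equal to $1$ or $\omega$.
\end{lemma}
\begin{proof}
We look for lower unipotent matrices $U_j$ over $\Fb[[u]]$ such that $U_j$ is the lower unipotent factor in the $LU$-decomposition of $g_j\cdot u^{\mathbf a_j}\varphi(U_{j-1})u^{-\mathbf a_j}$. The last matrix is integral, by our ordering of the exponents. Since $\varphi$ contracts $u\Fb[[u]]$, any solution modulo $u$ lifts to a solution.

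For a constant lower unipotent $U$, let $\mathrm{pr}_j(U)$ be the reduction modulo $u$ of $u^{\mathbf a_j}Uu^{-\mathbf a_j}$. A solution modulo $u$ exists when $g$ is in the image of
\[
(U_j,Z_j)_j\longmapsto\big(U_jZ_j\,\mathrm{pr}_j(U_{j-1})^{-1}\big)_j,
\]
where the $Z_j$ are invertible and upper triangular. The differential of this map is bijective at a point where $U_j=1$, the $Z_j$ are diagonal, and $\prod_jZ_j$ has distinct entries. So the map is dominant. The unramified parameters of the characters are the diagonal entries of $\prod_jZ_j$. Hence the condition on the ratios holds on a dense open subset of the source, and the image of that subset contains a dense open set.
\end{proof}

The groups $H^2(\Hom(\tau_j,\tau_i))$ need not vanish, so there are obstructions to deforming $\rb$ along with its graded pieces. We control them with the following lemma. The idea of degenerating a system of quadrics to one indexed by a graph of bounded degree is taken from \cite{AA16}.

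\begin{lemma}\label{quadrics}
Let $H_{ij}$, for $1\le i<j\le\ell$, be finite dimensional $\Fb$-spaces. Let $\Sigma$ be a set of pairs $(i,j)$ with $j\ge i+2$. For $(i,j)\in\Sigma$ put $Q_{ij}(x)=\sum_{i<l<j}\langle x_{il},x_{lj}\rangle$, where each pairing $H_{il}\times H_{lj}\to\Fb$ has rank greater than $32$. Then the common zero set of the $Q_{ij}$ has codimension $|\Sigma|$ in $\bigoplus H_{ij}$.
\end{lemma}
\begin{proof}
Give $H_{ij}$ the weight $2(j-i)^2+j$. The unique term of least weight in $Q_{ij}$ is the term $Q'_{ij}$ with $l=\lfloor(i+j)/2\rfloor$. By semicontinuity of fibre dimension, it suffices to treat the $Q'_{ij}$. Regard $Q'_{ij}$ as an edge joining the vertices $(i,l)$ and $(l,j)$. This gives a simple graph in which each vertex lies on at most four edges.

Take the edges $\sigma\in\Sigma$ in turn, and choose a vector at each end of $\sigma$. We require a new vector at a vertex to be orthogonal, along every edge at that vertex, to the vectors chosen for earlier edges at the other end. This imposes at most $16$ linear conditions on each of the two new vectors. So we can also make them pair to $1$ along $\sigma$. Let $x_\sigma$ be their sum. Then $Q'_\sigma(\sum_{\sigma'}z_{\sigma'}x_{\sigma'})=z_\sigma^2$. Thus a linear subspace of dimension $|\Sigma|$ meets the zero set only at the origin.
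\end{proof}

\begin{prop}\label{reduce}
Suppose that $e\ge25p^2$ and that $\tau_i\not\cong\tau_{i+1}(1)$ for every deep $i$. Then $\rb$ is a limit of generic flagged representations $\rb'$ such that:
\begin{enumerate}
\item $\chi_1'\cdots\chi'_{n_i}$ and $\det\rb_i$ agree on $I_K$ for all $i$;
\item $d(c'_l)<e^*-5p^2$, unless $l=n_i$ with $i$ deep.
\end{enumerate}
\end{prop}
\begin{proof}
For $i<j$ put $H_{ij}=H^1(\Hom(\tau_j,\tau_i))$, with one exception: if $i$ is not deep, let $H_{i,i+1}$ be the subspace of classes of depth less than $e^*-7p^2$. The class of $\rb_{i+1}/\rb_{i-1}$ always lies in $H_{i,i+1}$.

\emph{Step 1: consecutive extensions.} After shrinking $\cG$ around $g^0$, we extend the classes in $H_{i,i+1}$ linearly to classes in $H^1(\Hom(\cT_{i+1},\cT_i))$. This gives an extension $\cE_i$ of $\cT_{i+1}$ by $\cT_i$ over $\cG\times H_{i,i+1}$. If $i$ is deep, then $H^2(\Hom(\tau_{i+1},\tau_i))=0$, and we make any choice using (F2).

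Suppose that $i$ is not deep. Let $b$ be the integer with $e^*-5p^2-2p\le pb<e^*-5p^2-p$. Multiply the bases of $\cT_{i+1}$ by $u^b$, and consider
\begin{equation}\label{block}
\begin{pmatrix}g_ju^{\mathbf a_j}&X_j\\0&u^{(p-1)b}g_j'u^{\mathbf a_j'}\end{pmatrix},
\end{equation}
where primes refer to $\cT_{i+1}$ and $X_j$ has entries in $\F[[u]]$. Lemma \ref{height} applies, since $(p-1)(b+2)\le e$.

Let $c\in H_{i,i+1}$, so that $d(c)\le pb-1$. The monomial basis vectors of $D(\Hom(\tau_{i+1},\tau_i))$ now have valuation at most $1-b$. By Lemma \ref{AS}, $c|_{G_\infty}$ is represented by matrices of valuation at least $-(p-1)b$. Multiplying them by the lower right block of \eqref{block} at $g^0$ gives integral matrices $X_j$. These define a class $\widetilde c$ of $G_K$ with $\widetilde c|_{G_\infty}=c|_{G_\infty}$. We claim that $d(\widetilde c)<e^*$. Then $\widetilde c=c$ by Lemma \ref{norms}, and doing this for a basis of $H_{i,i+1}$ defines $\cE_i$.

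If $\tau_i\not\cong\tau_{i+1}(1)$, the claim is Lemma \ref{orth}(3). Otherwise we must show that $\widetilde c$ is orthogonal to the unramified line in $H^1(\End\tau_i)$. Multiply one nonzero entry of one $g_j^0$ by $1+\varepsilon$, where $\varepsilon^2=0$. This is a deformation of $\tau_i$ which changes its determinant. It is trivial on inertia. Indeed, the matrices $C_g$ in Lemma \ref{height} are diagonal and unchanged, and the factor $1+\varepsilon$ is removed by a constant diagonal change of bases over $\overline k\otimes\F[\varepsilon]$. So its class spans the unramified line. By \eqref{block}, $\widetilde c$ extends along this deformation. The obstruction to extending it is the Tate pairing of the two classes, which therefore vanishes.

\emph{Step 2: a parameter space.} We construct affine $\cG$-schemes $Y_j$ with base points, carrying filtered families $\cR_1\subset\dots\subset\cR_j$. The graded pieces will be $\cT_1,\dots,\cT_j$, we will have $\cR_{i+1}/\cR_{i-1}=\cE_i$, and the filtration will split at the base point. Start with $Y_1=\cG$ and $\cR_1=\cT_1$.

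Given $Y_{j-1}$, work over $Y_{j-1}\times H_{j-1,j}$, near the base point with second coordinate $0$. Choose a quasi-isomorphism $\iota$ from a complex $C^0\to C^1\to C^2$ of finite free modules, whose differentials $\partial$ vanish at the base point, to the Herr complex of $\Hom(\cT_j,\cR_{j-2})$. Then $C^a$ has rank $\sum_{i\le j-2}\dim H^a(\Hom(\tau_j,\tau_i))$. Lift a cocycle for $\cE_{j-1}$ to a cochain $\gamma$ for $\Hom(\cT_j,\cR_{j-1})$. After adjusting the lift, $\partial\gamma=\iota(o)$ with $o\in C^2$. Define
\[
Y_j=\{\partial z+o=0\}\subset Y_{j-1}\times H_{j-1,j}\times C^1,
\]
and let $\cR_j$ be given by the cocycle $\gamma+\iota(z)$. The map $\iota$ remains a quasi-isomorphism after base change. This gives the following property.
\begin{enumerate}
\item[$(*)$] Over any affine scheme of finite type mapping to our open subset of $Y_{j-1}\times H_{j-1,j}$, every extension of $\cT_j$ by $\cR_{j-1}$ whose push-out is $\cE_{j-1}$ comes from a lift of that map to $Y_j$.
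\end{enumerate}
Above the base point exactly one $z$ gives the split extension, and we take it as the new base point.

Write $Y=Y_\ell$, with base point $y^0$. Put $H=\bigoplus_{i<j}H_{ij}$, and let $\Sigma$ be the set of pairs $(i,j)$ with $j\ge i+2$ and $\tau_i\cong\tau_j(1)$. We have added $\dim H$ variables and $|\Sigma|$ equations to $\cG$. So every irreducible component of $Y$ through $y^0$ has dimension at least
\begin{equation}\label{lower}
\dim\cG+\dim H-|\Sigma|.
\end{equation}

\emph{Step 3: the fibre over $g^0$.} Let $T$ be the tangent space at $y^0$ to this fibre, so that $\dim T\le\dim H$. A tangent vector gives a first order deformation of $\bigoplus\tau_i$ which is block upper triangular with constant diagonal. Its class defines a linear map $x:T\to H$. By $(*)$, for each $j$ there are tangent vectors which are zero on $Y_{j-1}$ and have arbitrary components $(x_{ij})_{i<j}$; at the later stages one takes split extensions. So $x$ is surjective, hence an isomorphism.

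A vector in the tangent cone of the fibre lifts to a point with values in $\Fb[\varepsilon]/\varepsilon^3$. The corresponding deformation then extends to second order with constant diagonal. Hence
\[
\sum_{i<l<j}x_{il}\cup x_{lj}=0\quad\text{in }H^2(\Hom(\tau_j,\tau_i))\cong\Fb,\qquad(i,j)\in\Sigma.
\]
Each cup product here is the restriction of a perfect Tate pairing. Put $\delta=f\dim\tau_i\dim\tau_l$. The full cohomology groups have dimension at least $e\delta$. By Lemmas \ref{orth}(2) and \ref{AS}, $H_{il}$ and $H_{lj}$ have codimension at most $(7p^2+1)\delta$ in them. So each pairing has rank at least $e-14p^2-2>32$. By Lemma \ref{quadrics}, the fibre has dimension at most $\dim H-|\Sigma|$ at $y^0$. Comparing with \eqref{lower}, we find that every component of $Y$ through $y^0$ dominates $\cG$.

\emph{Step 4: conclusion.} Write $\rb$ in block upper triangular form and multiply its $(i,j)$ block by $t^{j-i}$. This is a family over $\F[t]$, split at $0$ and isomorphic to $\rb$ elsewhere, whose consecutive classes lie in the $H_{i,i+1}$. By $(*)$, near $0$ it comes from a map to $Y$ sending $0$ to $y^0$. So $\rb$ occurs on a component of $Y$ through $y^0$. By Step 3, $\rb$ is a limit of fibres of $\cR_\ell$ at points over $\cG^\circ$.

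These fibres are generic flagged representations satisfying (1), by Lemma \ref{dissolve}. Suppose that $l$ is not of the form $n_i$ with $i$ deep. Then $c'_l$ is given by a $2\times2$ diagonal block of the triangularized matrices of some $\cT_i$ or of \eqref{block}. This block is integral, and its diagonal entries have valuations in $[0,(p-1)(b+1)]$. So $c'_l|_{G_\infty}$ is represented by an element of valuation at least $-p(b+1)$. Lemmas \ref{norms}, \ref{orth}(3) and \ref{AS} now give $d(c_l')\le p(b+1)<e^*-5p^2$.
\end{proof}

\section{Serre weights}
We can now prove the main theorem.

\begin{thm}\label{main}
Suppose that $e\ge 25p^2$. Let $\rb:G_K\to\GL_n(\Fb)$ have a Jordan--H\"older filtration with $\tau_i\not\cong\tau_{i+1}(1)$ for every deep $i$. Let $\mu$ be a regular Hodge type with $\det\rb_i|_{I_K}=\theta_1(\mu)\cdots\theta_{n_i}(\mu)$ for $i=\ell$ and for every deep $i$. Then $\rb$ has a crystalline lift of type $\mu$.

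If no index is deep, then $\rb$ has a crystalline lift of regular type $\mu$ if and only if $\det\rb|_{I_K}=\theta_1(\mu)\cdots\theta_n(\mu)$.
\end{thm}
\begin{proof}
The condition on $\det\rb$ is necessary, as one sees from the determinant of a lift. For existence, by (F3) it suffices to treat the generic flagged representations given by Proposition \ref{reduce}. Let $J=\{n_i:i\text{ deep}\}$. For these representations the equality
\begin{equation}\label{partial}
(\chi_1\cdots\chi_l)|_{I_K}=\theta_1(\mu)\cdots\theta_l(\mu)
\end{equation}
holds for $l\in J\cup\{n\}$, and $d(c_l)<e^*-5p^2$ for $l\notin J$.

Apply Lemma \ref{move} at the indices $l\in\{1,\dots,n-1\}\setminus J$ in decreasing order, each time choosing $\theta$ so that \eqref{partial} holds at $l$. The step at $l$ changes no other partial product of the characters. Its hypothesis is satisfied: the steps at indices greater than $l+1$ do not change $c_l$, and after a step at $l+1$ we still have $d(c_l)<e^*-4p^2$. Thus $\rb$ is a limit of generic flagged representations satisfying \eqref{partial} for all $l$. We conclude by Lemma \ref{ordinary} and (F3).
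\end{proof}

A Serre weight is an irreducible $\Fb$-representation of $\GL_n(k)$. It has a highest weight $a=(a_{\sigma,i})$, indexed by $\sigma:k\hookrightarrow\Fb$, with $0\le a_{\sigma,i}-a_{\sigma,i+1}\le p-1$. A Hodge type \emph{lifts} $a$ if $\mu_{\kappa,i}=a_{\sigma,i}+n-i$ for one $\kappa$ above each $\sigma$, and $\mu_{\kappa,i}=n-i$ for the other $\kappa$. The character $\theta_a=\prod_i\theta_i(\mu)$ does not depend on the lift. The set $W^{\mathrm{cris}}(\rb)$ consists of the Serre weights $a$ such that $\rb$ has a crystalline lift of some Hodge type lifting $a$.

\begin{cor}
If $e\ge25p^2$ and $\rb$ has a Jordan--H\"older filtration with no deep index, then
\[
W^{\mathrm{cris}}(\rb)=\{a:\theta_a=\det\rb|_{I_K}\}.
\]
For each such $a$, crystalline lifts exist in every Hodge type lifting $a$. \qed
\end{cor}

\begin{cor}\label{basechange}
Let $K/\Q_p$ be any finite extension, let $\rb:G_K\to\GL_n(\Fb)$ be continuous, and let $K'/K$ be finite with ramification index $N\ge25p^2/e$. Assume one of the following.
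\begin{enumerate}
\item For some Jordan--H\"older filtration, every $\rb_{i+1}/\rb_{i-1}$ has depth less than $e^*-7p^2/N$.
\item $K'=K(\pi^{1/N})$ and $p$ divides $N$.
\end{enumerate}
Then $\rb|_{G_{K'}}$ has a crystalline lift of every regular Hodge type $\mu$ for $K'$ with $\det\rb|_{I_{K'}}=\prod_i\theta_i(\mu)$.
\end{cor}
\begin{proof}
Refine the filtration to a Jordan--H\"older filtration over $K'$. Its two-step subquotients are subquotients of the $\tau_i$ or of the $\rb_{i+1}/\rb_{i-1}$. Restriction along an extension multiplies depths by at most the ramification index. In case (1), the new depths are therefore less than $Ne^*-7p^2$.

In case (2), the depths are at most $e^*$ over $K$, by Lemma \ref{orth}(1). They are still at most $e^*$ over $K(\pi^{1/p})$, whose Herbrand function is the identity on $[0,e^*]$. So over $K'$ they are at most $Ne^*/p=Ne^*-Ne<Ne^*-7p^2$. In both cases no index is deep over $K'$, and Theorem \ref{main} applies.
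\end{proof}

When $k=\F_2$, the semisimple case needs no bound on $e$, and follows from the first lemma of Section 5.

\begin{prop}
If $K/\Q_2$ is totally ramified (possibly $K=\Q_2$), then every semisimple $\rb:G_K\to\GL_n(\overline{\F}_2)$ has crystalline lifts of all regular Hodge types.
\end{prop}
\begin{proof}
Here $e\ge p-1$. By Lemma \ref{dissolve}, the family $\bigoplus_i\cT_i$ exhibits $\rb$ as a limit of generic flagged representations. Every mod $2$ character of $G_K$ is unramified, so Lemma \ref{ordinary} applies for every $\mu$.
\end{proof}

Bhatt, Gee and Kisin \cite{BGK26} prove $W^{\mathrm{cris}}(\rb)\subset W^{\mathrm{explicit}}(\rb)$ for semisimple $\rb$ over unramified fields, and conjecture equality. The proposition gives this equality for $\GL_n$ over $\Q_2$.

\begin{remark}\label{last}
Let $\overline r$ be an automorphic mod $p$ representation on a definite unitary group which is split at the places above $p$. Suppose that its local components there satisfy the hypotheses of the second part of Theorem \ref{main}. The theorem shows that crystalline lifts eliminate no Serre weight of $\overline r$ beyond those excluded by the determinant. We have not shown that the remaining weights are modular. The method of \cite{BLGG18} would require potentially diagonalizable lifts, together with a way to isolate one constituent of a Weyl module, and our limit argument supplies neither. Nor have we tried to optimize the constants $25p^2$ and $7p^2$.
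\end{remark}

\end{document}
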